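\documentclass[a4paper,11pt]{article}
\usepackage{a4wide}
\usepackage[utf8]{inputenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[linesnumbered,lined,ruled]{algorithm2e}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\opt}{\operatorname{Opt}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\ZZ}{\mathbb{Z}}

\begin{document}

\title{\bf A Good Characterization for\\ Square-Free 2-Matchings in General Graphs}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
A 2-matching is a set of edges that meets every vertex at most twice. Finding a largest 2-matching without cycles of length at most $k$ is polynomial-time solvable for $k\le 3$ and NP-hard for $k\ge 5$. The case $k=4$ has been open since 1980, and good characterizations were known only for special classes of graphs. In this paper, we prove a min-max theorem for all graphs: the optimum is already determined by a subfamily of the forbidden cycles for which the problem is polynomial-time solvable. Hence the problem is in $\mathrm{NP}\cap\mathrm{coNP}$, and it is not NP-hard unless $\mathrm{NP}=\mathrm{coNP}$. The same holds for square-free 2-matchings, for $(n-3)$-connectivity augmentation, and for $K_{t,t}$-free $t$-matchings with $t$ fixed. We also give a fixed-parameter algorithm. Polynomial-time solvability remains open.
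\end{abstract}

\section{Introduction}

A \emph{$t$-matching} of a simple graph is a set of edges that meets every vertex at most $t$ times. A largest $t$-matching can be found by a reduction to ordinary matchings. The problem becomes much harder when some subgraphs are forbidden. For a family $\cA$ of subgraphs, an edge set is \emph{$\cA$-free} if it contains no member of $\cA$.

The classical case is $t=2$ with all cycles of length at most $k$ forbidden. It was studied by Cornu\'ejols and Pulleyblank~\cite{CP80} as a relaxation of the Hamilton cycle problem. Papadimitriou proved that it is NP-hard for $k\ge5$ (see~\cite{CP80}), and Hartvigsen~\cite{Har84} gave a polynomial-time algorithm for $k=3$. For $k=4$ the complexity is unknown. It is also unknown when only the cycles of length four, called \emph{squares}, are forbidden. The latter problem is equivalent to making an $n$-vertex graph $(n-3)$-connected by adding as few edges as possible~\cite{BK12}. Since a square is a $K_{2,2}$, it extends naturally to the problem of finding a largest $K_{t,t}$-free $t$-matching, which is open in general graphs as well~\cite{IKT23}.

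The first question to ask about such a problem is whether it has a good characterization: \emph{is there a short proof that no larger solution exists?} We show that there is.

\begin{theorem}\label{thm:conp}
Given a graph $G$, a family $\cA$ of triangles and squares of $G$, and an integer $k$, the problem of deciding whether $G$ has an $\cA$-free $2$-matching with at least $k$ edges is in $\mathrm{NP}\cap\mathrm{coNP}$. For every fixed $t\ge3$, the same holds for $t$-matchings and families of $K_{t,t}$-subgraphs.
\end{theorem}

\smallskip\noindent\textbf{Previous results}\quad
In bipartite graphs, min-max theorems and polynomial-time algorithms are due to Hartvigsen~\cite{Har06}, Kir\'aly~\cite{Kir99}, Frank~\cite{Fra03} and Pap~\cite{Pap07}. In non-bipartite graphs, the known exact results restrict either the degrees or the way in which the forbidden subgraphs overlap. Nam~\cite{Nam94} solved the case of vertex-disjoint squares. Subcubic graphs, and more generally graphs of maximum degree $t+1$, were treated in~\cite{BK12,BV10,HL11,KY12}.

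The closest work to ours is by Iwamasa, Kobayashi and Takazawa~\cite{IKT23}. They gave a polynomial-time algorithm for families that split into edge-disjoint groups, each on a bounded number of vertices. They also solved the case of maximum degree at most $2t-1$, by showing that under this degree bound one can discard forbidden subgraphs until such groups remain. To the best of our knowledge, membership in coNP was not known for general graphs.

\smallskip\noindent\textbf{Our main contribution}\quad
We show that forbidden subgraphs can be discarded in \emph{every} graph, although we do not know how to decide efficiently which ones. For squares the result reads as follows. Let $\nu(G,\cA)$ be the largest size of an $\cA$-free $2$-matching of $G$.

\begin{theorem}\label{thm:minmax}
For every graph $G$ and every family $\cA$ of squares of $G$,
\[
\nu(G,\cA)=\min_{\cK}\ \nu(G,\cK),
\]
where $\cK$ ranges over the subfamilies of $\cA$ in which no two squares have exactly one common edge. For each such $\cK$, the number $\nu(G,\cK)$ can be computed in polynomial time.
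\end{theorem}

Our approach follows that of Shao and \v{Z}ivn\'y~\cite{SZ23} for weighted general factors. They simplify the constraints that are not expressible by matchings one at a time. A structural theorem then shows that a solution of the original instance lies within one local search of a solution of the simplified instance. We do the same with forbidden subgraphs. Suppose that two of them overlap badly, and take two solutions, each of which ignores one of the two. We prove that a constant number of exchange steps from the first solution towards the second gives a solution that respects both.

In~\cite{SZ23}, one recursive call suffices, and the result is a polynomial-time algorithm. We need two calls, and so \emph{we do not obtain a polynomial-time algorithm}. The recursion gives the certificate in Theorem~\ref{thm:conp} and the following algorithm.

\begin{theorem}\label{thm:fpt}
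Let $\cA$ be a family of squares of an $n$-vertex graph $G$. Suppose that one can delete $r$ squares from $\cA$ so that no two of the remaining ones have exactly one common edge. Then a largest $\cA$-free $2$-matching can be found in time $2^r n^{O(1)}$.
\end{theorem}

Both theorems have versions for $K_{t,t}$, which we prove at the same time. Next, a graph on $n\ge4$ vertices is $(n-3)$-connected if and only if its complement has no subgraph $K_{1,3}$ or $K_{2,2}$, that is, if and only if its complement is a square-free $2$-matching (see~\cite{BK12}). Thus Theorem~\ref{thm:conp} has the following consequence.

\begin{corollary}
Deciding whether an $n$-vertex graph can be made $(n-3)$-connected by adding at most $k$ edges is in $\mathrm{NP}\cap\mathrm{coNP}$.
\end{corollary}

\smallskip\noindent\textbf{Relation with jump systems and edge constraint satisfaction problems}\quad
We use two published theorems. The first was conjectured by Cunningham~\cite{Cun02} and proved by Kobayashi, Szab\'o and Takazawa~\cite{KST12}: the degree sequences of $\cA$-free $t$-matchings form a jump system. It supplies our exchange steps. The second is the algorithm of Kazda, Kolmogorov and Rol\'inek~\cite{KKR19} for Boolean edge-CSPs with even $\Delta$-matroid constraints. We verify certificates by a reduction to this problem. The reduction is that of~\cite{IKT23}. We only observe that it works for groups with a bounded vertex cover, which is necessary here because our groups may have arbitrarily many vertices.

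\smallskip\noindent\textbf{Organization}\quad
Section~\ref{sec:pre} contains definitions and the two cited theorems. In Section~\ref{sec:alg}, we state a structural result and a tractability result, and derive the certificate and the algorithm from them. The structural result is proved in Section~\ref{sec:structure}, and the tractability result in Section~\ref{sec:tame}.

\section{Preliminaries}\label{sec:pre}

Input graphs are simple, and $t\ge2$ is a fixed integer. We identify a subgraph without isolated vertices with its edge set. For an edge set $F$, let $d_F$ be its degree vector. We write $\chi_v$ for the unit vector of a vertex $v$. For $G=(V,E)$ and $b\colon V\to\{0,\dots,t\}$, a set $F\subseteq E$ is a \emph{$b$-matching} if $d_F\le b$, and a \emph{$b$-factor} if $d_F=b$.

\begin{definition}
An \emph{instance} is a triple $(G,b,\cA)$ with $G$ and $b$ as above. If $t=2$, then $\cA$ is a family of triangles and squares of $G$. If $t\ge3$, then $\cA$ is a family of subgraphs of $G$ isomorphic to $K_{t,t}$. For $\cK\subseteq\cA$, we denote by $\opt(\cK)$ the largest size of a $\cK$-free $b$-matching of $G$.
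\end{definition}

Clearly $\opt(\cA)\le\opt(\cK)$ for all $\cK\subseteq\cA$. Every member of $\cA$ is connected and $t$-regular, and has at most $2t$ vertices. Therefore \emph{a member of $\cA$ contained in a $b$-matching is a connected component of it}.

\begin{definition}[Conflicts]\label{def:conflict}
Two distinct members $D,D'$ of $\cA$ \emph{conflict in $\cA$} if one of the following holds.
\begin{enumerate}
\item $t=2$, they have exactly one common edge, and at least one of them is a square.
\item $t=2$, they are triangles with a common edge, and no square of $\cA$ has vertex set $V(D)\cup V(D')$.
\item $t\ge3$, they have a common edge, and $V(D)\ne V(D')$.
\end{enumerate}
A family is \emph{tame} if no two of its members conflict in it.
\end{definition}

The next lemma lets us work with factors.

\begin{lemma}\label{lem:pad}
Let $(G,b,\cA)$ be an instance and let $0\le 2k\le\sum_v b(v)$. Form $(G^+,b^+)$ by adding $\sum_v b(v)-2k$ new vertices, each adjacent to all vertices of $G$ and each with $b^+$-value $1$. Then, for every $\cK\subseteq\cA$, we have $\opt(\cK)\ge k$ if and only if $G^+$ has a $\cK$-free $b^+$-factor.
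\end{lemma}

\begin{proof}
A $b^+$-factor has exactly $k$ edges in $G$. Conversely, if $\opt(\cK)\ge k$, then there is a $\cK$-free $b$-matching $F$ with exactly $k$ edges. Join each vertex $v$ to $b(v)-d_F(v)$ new vertices, using every new vertex once. No member of $\cK$ contains a new edge.
\end{proof}

For $x,y\in\ZZ^V$, a \emph{step from $x$ towards $y$} is a vector $\chi_v$ with $x(v)<y(v)$ or a vector $-\chi_v$ with $x(v)>y(v)$.

\begin{definition}[Constant-parity jump system~\cite{BC95}]
A non-empty set $J\subseteq\ZZ^V$ is a \emph{constant-parity jump system} if it has the following \emph{exchange property}: for all $x,y\in J$ and every step $s$ from $x$ towards $y$, there is a step $r$ from $x+s$ towards $y$ with $x+s+r\in J$.
\end{definition}

\begin{theorem}[{\cite[Proposition~3.1]{KST12}; stated in this form in~\cite[Section~2.2]{IKT23}}]\label{thm:kst}
Let $G$ be a graph, let $b\le t$, and let $\cA$ be any family of $t$-regular complete multipartite subgraphs of $G$. The degree vectors of the $\cA$-free $b$-matchings of $G$ form a constant-parity jump system.
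\end{theorem}

Triangles, squares and the graphs $K_{t,t}$ are complete multipartite, so Theorem~\ref{thm:kst} applies to all our instances.

An \emph{even $\Delta$-matroid} is a family of sets whose incidence vectors form a constant-parity jump system. An instance of the \emph{Boolean edge-CSP} is a multigraph with, for each node, a family of allowed sets of incident edges. The task is to find an edge set that is allowed at every node.

\begin{theorem}[\cite{KKR19}]\label{thm:kkr}
The Boolean edge-CSP is solvable in polynomial time if the family at each node is an even $\Delta$-matroid given by the list of its members.
\end{theorem}

\section{Certificate and Algorithm}\label{sec:alg}

Everything follows from the next two theorems. The first is our structural result. It says that one of two conflicting subgraphs is always redundant.

\begin{theorem}\label{thm:structure}
Let $(G,b,\cA)$ be an instance, and suppose that $D$ and $D'$ conflict in $\cA$. Then
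\[
\opt(\cA)=\min\bigl\{\opt(\cA\setminus\{D\}),\ \opt(\cA\setminus\{D'\})\bigr\}.
\]
\end{theorem}

\begin{theorem}\label{thm:tame}
If $\cA$ is tame, then $\opt(\cA)$ can be computed in polynomial time.
\end{theorem}

\begin{remark}\label{rem:book}
Theorem~\ref{thm:structure} is false for two squares with \emph{two} common edges. Take $K_{2,m}$, $m\ge3$, with sides $\{u,v\}$ and $\{y_1,\dots,y_m\}$, and let $b=2$ on these vertices. For each $i$, add a triangle $y_iz_iz_i'$ with $b(z_i)=b(z_i')=1$. A $b$-factor uses both or neither of the edges $y_iz_i$ and $y_iz_i'$, so it joins $y_i$ to both or neither of $u$ and $v$. Hence every $b$-factor contains exactly one square $uy_ivy_j$, and each of these squares occurs in some $b$-factor. The family of all these squares is tame, and discarding any one of them increases the optimum. In particular, the families with bounded groups treated in~\cite{IKT23} do not suffice as certificates.
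\end{remark}

\begin{corollary}\label{cor:minmax}
For every instance, $\opt(\cA)=\min\{\opt(\cK)\mid \cK\subseteq\cA\text{ is tame}\}$.
\end{corollary}

\begin{proof}
Every subfamily gives an upper bound on $\opt(\cA)$. As long as the current family is not tame, Theorem~\ref{thm:structure} lets us delete a member without changing the optimum. This process ends with a tame family.
\end{proof}

\begin{proof}[Proof of Theorems~\ref{thm:conp} and~\ref{thm:minmax}]
Let $b=t$ at every vertex. A positive answer is certified by an $\cA$-free $t$-matching. By Corollary~\ref{cor:minmax}, a negative answer is certified by a tame family $\cK\subseteq\cA$ with $\opt(\cK)<k$. Tameness is checked from the definition, and the inequality is checked by Theorem~\ref{thm:tame}. This proves Theorem~\ref{thm:conp}. A family of squares is tame if and only if no two of its members have exactly one common edge, so Theorem~\ref{thm:minmax} follows too.
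\end{proof}

For the rest of this section, suppose that $\cA$ contains no triangles. Then whether two members conflict does not depend on the other members. Let $N_\cA(D)$ be the set of members of $\cA$ that conflict with $D$. A set $\cR$ \emph{covers} $\cA$ if it contains a member of every conflicting pair of $\cA$. Our algorithm is given in Algorithm~\ref{alg:main}.

\begin{algorithm}[ht]
\caption{Computing $\opt(\cA)$ for a family $\cA$ without triangles}\label{alg:main}
\SetKwInOut{Input}{Input}\SetKwInOut{Output}{Output}
\SetKwFunction{Tame}{Tame}\SetKwFunction{Main}{Main}
\SetKwProg{Fn}{Function}{:}{}
\Fn{\Tame}{
\Input{A tame family $\cA$.}
\Output{$\opt(\cA)$, computed by Theorem~\ref{thm:tame}.}
}
\BlankLine
\Fn{\Main}{
\Input{A family $\cA$ and a set $\cR$ that covers $\cA$.}
\Output{$\opt(\cA)$.}
\lIf{$\cR\cap\cA=\emptyset$}{\KwRet \Tame{$\cA$}}
Pick any $D\in\cR\cap\cA$\;
$k_1\leftarrow$ \Main{$\cA\setminus\{D\},\ \cR\setminus\{D\}$}\;
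$k_2\leftarrow$ \Main{$\cA\setminus N_\cA(D),\ \cR\setminus\{D\}$}\;
\KwRet $\min\{k_1,k_2\}$\;
}
\end{algorithm}

\begin{lemma}\label{lem:alg}
Algorithm~\ref{alg:main} returns $\opt(\cA)$ and calls the function {\tt Tame} at most $2^{|\cR|}$ times.
\end{lemma}

\begin{proof}
We first show that for every $D\in\cA$,
\begin{equation}\label{eq:branch}
\opt(\cA)=\min\bigl\{\opt(\cA\setminus\{D\}),\ \opt(\cA\setminus N_\cA(D))\bigr\}.
\end{equation}
We use induction on $|N_\cA(D)|$. The claim is clear if $N_\cA(D)$ is empty. Otherwise, pick $D'\in N_\cA(D)$. By Theorem~\ref{thm:structure} and the induction hypothesis for $\cA\setminus\{D'\}$, the number $\opt(\cA)$ is the least of
\[
\opt(\cA\setminus\{D\}),\qquad \opt(\cA\setminus\{D,D'\}),\qquad \opt(\cA\setminus N_\cA(D)).
\]
The second number is at least the first, and~\eqref{eq:branch} follows.

In both recursive calls, $D$ belongs to no conflicting pair, so $\cR\setminus\{D\}$ covers the new family. If $\cR\cap\cA=\emptyset$, then $\cA$ is tame. The lemma now follows from~\eqref{eq:branch} by induction on $|\cR|$.
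\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:fpt}]
A smallest set $\cR$ that covers $\cA$ is a minimum vertex cover of the graph of conflicts. It has at most $r$ members and is found in time $2^rn^{O(1)}$ by the usual branching on an edge. Lemma~\ref{lem:alg} then gives the optimal value.

To find a solution, go through the edges of $G$. Delete an edge, together with the members of $\cA$ containing it, whenever this leaves the optimal value unchanged. The set $\cR$ covers the family throughout. Each edge that is kept lies in every optimal solution of the final graph, so the kept edges form an optimal solution. The same proof applies to families of $K_{t,t}$-subgraphs.
\end{proof}

\section{Proof of Theorem~\ref{thm:structure}}\label{sec:structure}

Let $k$ be the minimum on the right-hand side of Theorem~\ref{thm:structure}. We have to show that $\opt(\cA)\ge k$. By Lemma~\ref{lem:pad}, it suffices to prove the following statement for all instances.

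\begin{lemma}\label{lem:key}
Suppose that $D$ and $D'$ conflict in $\cA$. If $G$ has an $(\cA\setminus\{D\})$-free $b$-factor $Z$ and an $(\cA\setminus\{D'\})$-free $b$-factor $Z'$, then it has an $\cA$-free $b$-factor.
\end{lemma}

The plan is to remove the edges of $D$ and $D'$, to make a few exchange steps in the rest of the graph, and to put some of the removed edges back so that they lie in a large component.

\subsection{Demands}

We may assume that $D\subseteq Z$ and $D'\subseteq Z'$, since otherwise we are done. Then $b=t$ on $V(D)\cup V(D')$, $D$ is a component of $Z$, and $D'$ is a component of $Z'$. Let $X=D\cup D'$, and let $uv$ be a common edge of $D$ and $D'$.

The \emph{demand} of a $b$-matching $Y$ of $G-X$ is the vector $b-d_Y$. Let $J$ be the set of demands of the $\cA$-free $b$-matchings of $G-X$. Apply Theorem~\ref{thm:kst} to $G-X$ and the members of $\cA$ that lie in it. It follows that $J$ is a constant-parity jump system. The sets $Z\setminus X$ and $Z'\setminus X$ are $\cA$-free, so $J$ contains their demands
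\[
x=d_{Z\cap X}\qquad\text{and}\qquad y=d_{Z'\cap X}.
\]
Both vectors equal $t$ on $V(D)\cap V(D')$ and vanish outside $V(D)\cup V(D')$.

We call a vector $z$ \emph{good} if $z\in J$ implies that $G$ has an $\cA$-free $b$-factor. Our goal is to find a good vector in $J$.

\begin{lemma}\label{lem:safe}
Let $Y$ be an $\cA$-free $b$-matching of $G-X$ with demand $z$, and let $R\subseteq X$ satisfy $d_R=z$. If every edge of $R$ lies in a component of $Y\cup R$ with more than $2t$ vertices, then $Y\cup R$ is an $\cA$-free $b$-factor. In particular, if $R\subseteq X$ is connected and has more than $2t$ vertices, then $d_R$ is good.
\end{lemma}

\begin{proof}
The set $Y\cup R$ is a $b$-factor. A member of $\cA$ contained in it is a component with at most $2t$ vertices. Such a component has no edge of $R$, so it lies in $Y$, which is impossible.
\end{proof}

When $X$ is bipartite, a single exchange may give a demand with different sums on the two sides, and such a demand is not the degree vector of any $R\subseteq X$. The next lemma restores the balance.

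\begin{lemma}\label{lem:balance}
Suppose that each step from $x$ towards $y$ is given a type, $\alpha$ or $\beta$. Let $s$ be such a step of type $\alpha$, and let $s'$ be one of type $\beta$. Then there are steps $r$ of type $\alpha$ or $r'$ of type $\beta$, or both, such that $J$ contains one of
\[
x+s+r',\qquad x+s'+r,\qquad x+s+s'+r+r'.
\]
\end{lemma}

\begin{proof}
All vectors below lie coordinatewise between $x$ and $y$, so all steps used have a type. By the exchange property, $x+s+r_1\in J$ for some step $r_1$. If $r_1$ has type $\beta$, we are done. Otherwise neither $s$ nor $r_1$ changes the coordinate of $s'$, so $s'$ is a step from $x+s+r_1$ towards $y$. Hence $z=x+s+r_1+s'+r_2\in J$ for some step $r_2$. If $r_2$ has type $\beta$, we are done.

Otherwise, apply the exchange property to $x$, $z$ and the step $s'$. The second step is one of $s,r_1,r_2$, and all three have type $\alpha$.
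\end{proof}

\subsection{Triangles and squares}

Let $t=2$. We write paths and cycles as sequences of vertices. If exactly one of $D,D'$ is a square, we may assume by symmetry that it is $D$. There are four cases.

\medskip\noindent\textbf{Case I:} $D=uvp_1p_2$ and $D'=uvq_1q_2$ are squares on six distinct vertices.

All demands that we consider equal $2$ at $u$ and $v$, and we record their values at $(p_1,p_2,q_1,q_2)$. The following six vectors are good by Lemma~\ref{lem:safe}.
\[
\begin{array}{c|l@{\qquad\qquad}c|l}
\text{vector} & R & \text{vector} & R\\ \hline
(1,2,1,0) & \text{path } p_1p_2uvq_1 & (2,2,2,2) & \text{cycle } up_2p_1vq_1q_2\\
(2,1,0,1) & \text{path } p_2p_1vuq_2 & (1,2,2,1) & \text{path } p_1p_2uvq_1q_2\\
(2,2,1,1) & \text{path } q_1vp_1p_2uq_2 & (2,1,1,2) & \text{path } p_2p_1vuq_2q_1
\end{array}
\]
We claim that $(1,1,1,1)$ is good as well. Let $Y$ be an $\cA$-free $b$-matching of $G-X$ with this demand.
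\begin{itemize}
\item Suppose that $Y$ contains a path from $p_1$ to $q_1$ or a path from $p_2$ to $q_2$. Take $R=\{p_1p_2,\,q_2u,\,uv,\,vq_1\}$. All six vertices lie in one component of $Y\cup R$, and Lemma~\ref{lem:safe} applies.
\item Otherwise, let $R$ consist of the two paths $p_1vq_1$ and $p_2uq_2$. A cycle of $Y\cup R$ that uses an edge of $R$ contains one of these paths. Since $Y$ does not join the ends of that path, the cycle contains the other path too, and so has length at least six. Hence $Y\cup R$ is an $\cA$-free $b$-factor.
\end{itemize}

The only edge of $X\setminus D$ that can lie in $Z$ is $q_1q_2$. If it does, then $x=(2,2,1,1)$ is good. So let $x=(2,2,0,0)$. Similarly, $y$ is $(0,0,2,2)$ or $(1,1,2,2)$. Thus there are four steps from $x$ towards $y$. Give $\chi_{q_1}$ and $-\chi_{p_2}$ type $\alpha$, and give $\chi_{q_2}$ and $-\chi_{p_1}$ type $\beta$. Apply Lemma~\ref{lem:balance} with $s=\chi_{q_1}$ and $s'=\chi_{q_2}$. Its first two outcomes are the three vectors in the left half of the table. Its third outcome is $(1,1,1,1)$ or one of the three vectors in the right half. All of them are good.

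\medskip\noindent\textbf{Case II:} $D=uvp_1p_2$ and $D'=uvq_1q_2$ are squares on fewer than six vertices.

Since $uv$ is their only common edge, we have $p_1\ne q_1$ and $p_2\ne q_2$, and exactly one of $p_1=q_2$ and $p_2=q_1$ holds. By the symmetry between $u$ and $v$, we may write $D=uvwp$ and $D'=uvqw$ with five distinct vertices. Every edge of $X$ meets both $V(D)$ and $V(D')$, so $x=d_D$ and $y=d_{D'}$. The steps from $x$ towards $y$ are $\chi_q$ and $-\chi_p$. By the exchange property, $J$ contains $x+2\chi_q$ or $x+\chi_q-\chi_p$. These are the degree vectors of the cycle $uvqwp$ and of the path $puvwq$. Both are good.

\medskip\noindent\textbf{Case III:} $D=uvp_1p_2$ is a square and $D'=uvq$ is a triangle.

Since $uv$ is their only common edge, $q\notin V(D)$. We have $x=d_D$, and the steps from $x$ towards $y$ are $\chi_q$, $-\chi_{p_1}$ and $-\chi_{p_2}$. By the exchange property, $J$ contains one of
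\[
x+2\chi_q,\qquad x+\chi_q-\chi_{p_1},\qquad x+\chi_q-\chi_{p_2}.
\]
These are the degree vectors of the cycle $uqvp_1p_2$, the path $p_1p_2uvq$ and the path $p_2p_1vuq$. All three are good.

\medskip\noindent\textbf{Case IV:} $D=uvp$ and $D'=uvq$ are triangles.

Here $x=d_D$ and $y=d_{D'}$, so some $\cA$-free $b$-matching $Y$ of $G-X$ has demand $x+2\chi_q$ or $x+\chi_q-\chi_p$. Let $R$ be the cycle $puqv$ or the path $puvq$, respectively. A member of $\cA$ contained in the $b$-factor $Y\cup R$ must use an edge of $R$, so it is the component that contains $u,v,p,q$. It is then a square on these four vertices. By Definition~\ref{def:conflict}, $\cA$ has no such square.

\medskip
This proves Lemma~\ref{lem:key} for $t=2$.

\subsection{Complete bipartite graphs}

Let $t\ge3$. Let $D$ have sides $U\ni u$ and $W\ni v$, and let $D'$ have sides $U'\ni u$ and $W'\ni v$. Put $P=V(D)\setminus V(D')$ and $Q=V(D')\setminus V(D)$. Then $|P|=|Q|\ge1$. Since $t\ge 3$, the graph $D$ stays connected when at most two edges are deleted. We use this without further mention when applying Lemma~\ref{lem:safe}.

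Suppose that $Z$ contains an edge of $X\setminus D$. This edge is $qq'$ with $q\in Q\cap U'$ and $q'\in Q\cap W'$. Then $Z-uv-qq'+qv+q'u$ is a $b$-factor that does not contain $D$, and its two new edges lie in a component with more than $2t$ vertices. So it is $\cA$-free.

We may therefore assume that $x=d_D$. The steps from $x$ towards $y$ are the vectors $\chi_q$ with $q\in Q$ and the vectors $-\chi_p$ with $p\in P$ and $y(p)<t$. Up to the symmetry between $u$ and $v$, there are three cases.

\medskip\noindent\textbf{Case I:} $Q$ meets both $U'$ and $W'$.

Give type $\alpha$ to the steps $\chi_q$ with $q\in U'$ and $-\chi_p$ with $p\in W$. Give type $\beta$ to the steps $\chi_q$ with $q\in W'$ and $-\chi_p$ with $p\in U$. Fix $q\in Q\cap U'$ and $q'\in Q\cap W'$, and apply Lemma~\ref{lem:balance} with $s=\chi_q$ and $s'=\chi_{q'}$. Below, $q_2\in Q\cap U'$, $q_2'\in Q\cap W'$, $p\in P\cap W$ and $p'\in P\cap U$. Up to the symmetry between $u$ and $v$, the resulting vector $z\in J$ appears in the following table, together with a set $R\subseteq X$ such that $d_R=z$.
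\[
\begin{array}{l|l}
z-x & R\\ \hline
\chi_q-\chi_{p'} & D-p'v+qv\\
\chi_q+\chi_{q_2'} & D-uv+qv+q_2'u\\
\chi_q+\chi_{q'}-\chi_p-\chi_{p'} & D-pu-p'v+qv+q'u\\
\chi_q+\chi_{q'}+\chi_{q_2}-\chi_{p'}\quad(q_2\ne q) & D-uv-p'v+qv+q_2v+q'u\\
2\chi_q+\chi_{q'}-\chi_{p'} & D-p'v+qv+qq'\\
\chi_q+\chi_{q'}+\chi_{q_2}+\chi_{q_2'} & D-uv+qv+q'u+q_2q_2'
\end{array}
\]
The set $R$ is connected and has more than $2t$ vertices, except in the last row when $q_2\ne q$ and $q_2'\ne q'$.

In this exceptional situation, let $Y$ be an $\cA$-free $b$-matching of $G-X$ with demand $z$. Suppose that $Y\cup R$ contains a member $K$ of $\cA$. All edges of $R$ other than $q_2q_2'$ lie in a component with more than $2t$ vertices, so $K\cap R=\{q_2q_2'\}$. Hence $Y$ contains a path from $q_2$ to $q_2'$. Now take
\[
R'=D-uv+q_2v+q'u+qq_2'.
\]
Then $d_{R'}=z$, and all edges of $R'$ lie in one component of $Y\cup R'$. Lemma~\ref{lem:safe} applies.

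\medskip\noindent\textbf{Case II:} $Q\subseteq U'$ and $W'\ne W$.

Here $W'\subseteq V(D)$, so $W'$ contains a vertex $w\in U$ in addition to $v\in W$. Fix $q\in Q$. By the exchange property, $J$ contains $x+\chi_q+\chi_{q_2}$ for some $q_2\in Q$, or $x+\chi_q-\chi_p$ for some $p\in P$. The first vector is good by $R=D-wv+qw+q_2v$. For the second, let $w'$ be the vertex of $\{v,w\}$ that is adjacent to $p$ in $D$, and take $R=D-pw'+qw'$.

\medskip\noindent\textbf{Case III:} $Q\subseteq U'$ and $W'=W$.

Here $P\subseteq U$. Every edge of $X$ at a vertex of $P$ ends in $V(D')$, so $y$ vanishes on $P$. Give type $\alpha$ to all steps $\chi_q$ and type $\beta$ to all steps $-\chi_p$. By Lemma~\ref{lem:balance}, $J$ contains a vector
\[
x+\chi_q-\chi_p\qquad\text{or}\qquad x+\chi_q+\chi_{q_2}-\chi_p-\chi_{p_2},
\]
where $q,q_2\in Q$ and $p,p_2\in P$ need not be distinct. The first is good by $R=D-pv+qv$. The second is good by $R=D-pv-p_2w+qv+q_2w$ for any $w\in W\setminus\{v\}$.

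\medskip
This completes the proof of Lemma~\ref{lem:key}, and hence of Theorem~\ref{thm:structure}. \qed

\section{Proof of Theorem~\ref{thm:tame}}\label{sec:tame}

Call two members of $\cA$ \emph{adjacent} if they have a common edge. A \emph{cluster} is a connected component of $\cA$ under adjacency. Members of different clusters are edge-disjoint. We first show that the clusters of a tame family have small vertex covers, and then reduce to Theorem~\ref{thm:kkr}.

\subsection{The structure of tame families}

\begin{lemma}\label{lem:cover}
If $\cA$ is tame, then for every cluster there is a set of at most $2t$ vertices that meets all edges of its members.
\end{lemma}

\begin{proof}
If $t\ge3$, then all members of a cluster have the same vertex set, and we are done. So let $t=2$.

We first consider the squares of $\cA$ alone. Two adjacent squares have exactly two common edges. If these edges are disjoint, then the squares have the same vertex set. Otherwise the squares are $uxvy$ and $uxvz$ with $y\ne z$, and we say that they are \emph{hinged at} $\{u,v\}$.

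We claim that if $D=uxvy$ and $D'=uxvz$ are hinged at $\{u,v\}$, then every square $D''$ adjacent to $D$ is hinged with $D$ at $\{u,v\}$. There are two other possibilities.
\begin{itemize}
\item $V(D'')=V(D)$. Then $D''$ contains two disjoint edges of $D$, and so exactly one of $ux$ and $xv$. It does not contain $z$. Hence it has exactly one edge in common with $D'$.
\item $D''$ is hinged with $D$ at $\{x,y\}$. By symmetry, $D''=xuyw$ with $w\notin V(D)$. Then $v\notin V(D'')$, and the neighbours of $u$ in $D''$ are $x$ and $y$. Hence $ux$ is the only common edge of $D''$ and $D'$.
\end{itemize}
Both contradict tameness, which proves the claim. Consequently, each connected component $\mathcal S$ of the squares of $\cA$ under adjacency is of one of two kinds. Either all its squares have the same vertex set, or it has at least two squares and any two adjacent ones are hinged at the same pair $\{u,v\}$.

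Now we consider the triangles. If a triangle $T$ is adjacent to a square $D$, then by tameness they have two common edges, so $V(T)\subseteq V(D)$. Conversely, $V(T)\subseteq V(D)$ implies that $D$ contains two edges of $T$. Two distinct squares that both contain two edges of $T$ are adjacent. Moreover, by tameness, two adjacent triangles lie on the vertex set of a common square of $\cA$. It follows that a cluster is either a single triangle, or consists of one component $\mathcal S$ and of triangles lying on vertex sets of squares of $\mathcal S$.

A single triangle has three vertices. If $\mathcal S$ is of the first kind, then the cluster has four vertices. Suppose that $\mathcal S$ is of the second kind. Then $\{u,v\}$ meets every edge of every square of $\mathcal S$. Let $T$ be a triangle on the vertex set of $D=uxvy\in\mathcal S$. We may assume that $D$ is adjacent to a square $D'=uxvz$. If $T$ were $uxy$ or $vxy$, then it would have exactly one edge in common with $D'$. So $T$ contains both $u$ and $v$, and $\{u,v\}$ meets all its edges.
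\end{proof}

\subsection{The reduction}

By Lemma~\ref{lem:pad}, applied for each $k$, it suffices to decide whether a graph $G=(V,E)$ has an $\cA$-free $b$-factor when $\cA$ is tame.

Partition $E$ into \emph{blocks}. The edges of the members of each cluster form a block, and every other edge is a block by itself. Each member of $\cA$ lies within one block. For a block $B$, let $J_B$ be the set of degree vectors of the $\cA$-free $b$-matchings contained in $B$. Then $G$ has an $\cA$-free $b$-factor if and only if one can choose $z_B\in J_B$ for every block $B$ with $\sum_B z_B=b$.

By Theorem~\ref{thm:kst}, each $J_B$ is a constant-parity jump system. By Lemma~\ref{lem:cover}, a $b$-matching in $B$ has at most $2t^2$ edges. Since $t$ is fixed, $J_B$ can be listed in polynomial time.

We build a Boolean edge-CSP instance as in~\cite{IKT23}. It has a node for each vertex of $G$ and a node for each block. Each block is joined to each of its vertices by $t$ parallel edges, called \emph{links}.
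\begin{itemize}
\item At a vertex $v$, the allowed sets are the sets of exactly $b(v)$ incident links. If there is no such set, then $G$ has no $b$-factor.
\item At a block $B$, a set $L$ of incident links is allowed if $c_L\in J_B$, where $c_L(v)$ is the number of links of $L$ that end at $v$.
\end{itemize}
This instance has a solution if and only if the vectors $z_B$ exist. Every allowed set has at most $4t^2$ links, so all allowed sets can be listed in polynomial time.

The family at a vertex is the set of bases of a uniform matroid, and hence an even $\Delta$-matroid. It remains to check the family at a block $B$. Let $L$ and $L'$ be allowed, and let $\ell\in L\Delta L'$ end at $v$. There are two cases.
\begin{itemize}
\item Toggling $\ell$ in $L$ changes $c_L$ by a step towards $c_{L'}$. The exchange property of $J_B$ gives a second step, at some vertex $w$. This step is realized by toggling a link of $(L\Delta L')\setminus\{\ell\}$ that ends at $w$.
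\item Otherwise, $L\Delta L'$ contains a link $\ell'$ ending at $v$ such that exactly one of $\ell,\ell'$ is in $L$. Toggling both leaves $c_L$ unchanged.
\end{itemize}
In both cases, $L\Delta\{\ell,\ell'\}$ is allowed for some $\ell'\in(L\Delta L')\setminus\{\ell\}$. So the family at $B$ is an even $\Delta$-matroid, and Theorem~\ref{thm:kkr} solves the instance in polynomial time. This proves Theorem~\ref{thm:tame}. \qed

\end{document}
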